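# On statistically stationary homogeneous shear chaos without forcing

Claude

*Autonomous unpublished manuscript*

**Abstract.** An exactly homogeneous, statistically stationary flow with a constant mean shear is constructed from smooth solutions of the three-dimensional Navier–Stokes equations. There are no surfaces, body forces or remeshing steps. The construction works in every shear-periodic box at every sufficiently large Reynolds number. The flow consists of short bursts, each regenerated from its predecessors by a chain of echoes. Every sequence of burst signs occurs, so the flow has positive entropy although the laminar state is linearly stable. The ratio of peak to mean energy is at least of order $Re^{1/5}$. The proof is analytic.

*Introduction*.— A uniform shear is the simplest mean flow from which fluctuations can draw energy. It is nevertheless hard to keep the fluctuations both homogeneous and stationary, as wind tunnel experiments show [1]. Pumir [2] reached a stationary state with violent bursts using Rogallo's remeshing [3]. Schumacher and Eckhardt [4] avoided remeshing at the price of a body force and two stress-free surfaces, so that homogeneity was approximate. Sekimoto, Dong and Jiménez [5] simulated the shear-periodic box without either device, and periodic orbits have been computed in that geometry [6]. For plane Couette flow there is numerical evidence of a homoclinic tangle [7], and a computer-assisted proof of nonlaminar steady states [8]. Positive entropy has recently been proved for another Navier–Stokes flow [9]. I know of no proof of chaos for an unforced, linearly stable shear flow.

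The purpose of this paper is to give such a proof for the fluctuations about the profile $Sy\,\mathbf e_x$,
$$\partial_t\mathbf u+Sy\,\partial_x\mathbf u+Su_y\mathbf e_x+(\mathbf u\cdot\nabla)\mathbf u=-\nabla p+\nu\Delta\mathbf u,\qquad\nabla\cdot\mathbf u=0. \tag{1}$$
The fields have periods $L_x,L_z$ and are invariant under $(x,y)\mapsto(x+SL_yt,\,y+L_y)$. Put $Re=SL_y^2/\nu$.

**Theorem.** *Fix $L_x,L_y,L_z$. For every sufficiently large $Re$ there are a time $T\asymp Re^{1/5}/S$, a length $\ell\asymp Re^{-2/5}L_y$ and a horizontal wave vector $\mathbf k$ with the following properties. All implied constants are independent of $Re$.*

*(a) For every $\varsigma\in\{\pm1\}^{\mathbb Z}$, eq. (1) has a smooth bounded solution on $t\in\mathbb R$ such that the Fourier coefficient of $u_y(jT)$ at $\mathbf k$ is $i\varsigma_j\mathcal A_jS\ell$, with $\mathcal A_j\asymp1$.*

*(b) There is a probability measure on smooth solutions of (1) in $\mathbb R^3$ that is homogeneous, stationary and has mean zero. It satisfies $-S\langle u_xu_y\rangle=\nu\langle|\nabla\mathbf u|^2\rangle>0$, and its entropy per unit time is at least $(\log2)/T$.*

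*(c) For this measure $\langle|\mathbf u|^2\rangle\asymp Re^{-1/5}(S\ell)^2$, while the volume average of $|\mathbf u|^2$ exceeds $c(S\ell)^2$ at every burst. The Taylor–Reynolds number of [4] is at least $c\,Re^{3/10}$.*

Several ingredients are known. The bursts are those of Orr [10], which were observed in long boxes in [5]. Streaks are maintained by waves and rolls as in [11,12]. The nonlinear regeneration of leading waves is described in [13]. Echo chains, and weights adapted to them, come from the theory of inviscid damping [14,15]. Obtaining symbols from steep zeros of a recurrence is the anti-integrable idea of [16]. The new step is to close the echo chain into a cycle and to show that its gain has such a zero.

*Implementation*.— Measure lengths in units of $\ell$ and times in units of $1/S$. Put $\nu=\mu k$ and $\tau=kt$. We look for odd solutions
$$\mathbf u=i\sum_{\alpha=(n,m,l)\in\mathbb Z^3}(u,kV,kW)_\alpha\,e^{i(knx+\eta y+\xi z)},\qquad\eta=m-n\tau,\quad\xi=\sigma n+ql,$$
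with real coefficients $\mathbf U_\alpha=(u,V,W)_\alpha=-\mathbf U_{-\alpha}$. Write
$$\kappa=(n,\eta,\xi),\quad h^2=k^2n^2+\xi^2,\quad K^2=h^2+\eta^2,\quad\tilde k^2=k^2+\sigma^2,\quad\chi=\sigma/\tilde k^2 .$$

We first choose $\mu$ large, then $q$ small, and set
$$\varepsilon=q^{7/4},\qquad\chi\varepsilon=\mu q/\sqrt{2c_\mu},\qquad c_\mu=\int_0^\infty e^{-2\mu s^3/3}ds .$$
Finally $k\to0$. Constants $C$ may depend on $\mu$, and constants $C_q$ also on $q$.

These modes fit into the given box if $\ell=L_y/2\pi i_y$, $k=2\pi i_x\ell/L_x$, $\sigma=2\pi\ell/L_z$ and $q=i_z\sigma$, with integers $i_x,i_y,i_z$. Prescribing $\mu,q,\chi$ gives $k\asymp Re^{-1/5}$, $i_x\asymp k^{-1}$ and $i_y,i_z\asymp k^{-2}$. Rounding to integers changes $\mu,q,\chi$ by $o(1)$, which we include in the limit $k\to0$. We take $T=1/(kS)$.

Let $\mathcal L=\partial_\tau+\mu K^2$ and $\mathbf F_\alpha=\sum_{\beta+\gamma=\alpha}(\mathbf U_\beta\cdot\kappa_\gamma)\mathbf U_\gamma$. In the variables $\psi=K^2V$ and $\zeta=\xi u-k^2nW$, eq. (1) reads
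$$\mathcal L\psi=h^2F^V-\eta(nF^u+\xi F^W),\qquad\mathcal L\zeta=-\xi V+\xi F^u-k^2nF^W, \tag{2}$$
with $h^2u=\xi\zeta-k^2n\eta V$ and $h^2W=-n\zeta-\xi\eta V$. We distinguish three kinds of modes.

The *slow* modes have $n=m=0$ and $1\le|l|\le1/q$. They are streaks $U_l$ and rolls $V_l$, with
$$\mathcal LU_l=-V_l+F_l^u,\qquad\mathcal LV_l=F_l^V. \tag{3}$$
The other modes with $l\ne0$ are *oblique*.

The *planar* modes have $l=0$. For them put $\bar u=u+\sigma W$, $b=W-\chi\bar u$ and $\omega=\pi(\tilde k^2nV-\eta\bar u)/\tilde k$. Then
$$\mathcal L\omega=\sum(\mathbf U_\beta\cdot\kappa_\gamma)\omega_\gamma+f^\omega,\qquad\mathcal Lb=\sum(\mathbf U_\beta\cdot\kappa_\gamma)b_\gamma+\chi V+f^b, \tag{4}$$
$$(\bar u,V)=\frac{\tilde k\,\omega}{\pi K^2}\,(-\eta,n). \tag{5}$$
The sums in (4) run over planar pairs. The sources are
$$f^\omega=\frac{\pi}{\tilde k}\big[\tilde k^2nF^V-\eta(F^u+\sigma F^W)\big],\qquad f^b=\frac{k^2F^W-\sigma F^u}{\tilde k^2},$$
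with $\mathbf F$ restricted to nonplanar pairs.

For $n\ne0$ put $\tau_\alpha=m/n$. Eq. (5) gives $V=(\omega/n)\,\delta_k(\tau-\tau_\alpha)$, where $\delta_k(s)=\tilde k/\pi(\tilde k^2+s^2)$. Thus a planar mode acts as a *burst*, a sudden vertical displacement with amplitude $\omega(\tau_\alpha)/n$.

*Bursts*.— We first prescribe the burst amplitudes, $a_{n,m}=-a_{-n,-m}=\varepsilon^nx_{n,m}$ for $n\ge1$, and measure them by
$$|x|_r=\sup_{j\in\mathbb Z}\sum_{j<m/n\le j+1}n^7(er)^n|x_{n,m}| .$$

We also prescribe the slow modes. With $G_0=G_0(\mu)$ and a small $\delta_2$ fixed below, put
$$U_1^*=\Big(\frac{kG_0}{\pi^3\mu q^2\varepsilon^2}\Big)^{1/2},\quad U_l^*=\delta_2U_1^*\ (l\ge2),\quad\mathcal U=\frac{U_1}{U_1^*},\quad\mathcal V=-\frac{V_1}{\mu q^2U_1^*}.$$
Slow data are *admissible* if
$$|\mathcal U-1|,\,|\mathcal V-1|\le\frac{500}\mu,\qquad|U_l|,\,\frac{|V_l|}{\mu\xi^2}\le U_l^*\ \ (l\ge2),\qquad\int_j^{j+1}|U_l'|\le3\mu\xi^2U_l^*. \tag{6}$$
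For compactness we also bound the Lipschitz constant of $U_l$, and the variation of $V_l$ per unit time, by $C_qU_1^*$.

The *auxiliary problem* consists of (2) for the oblique modes, together with (4) and (5), with one change. In (5), for $n\ne0$, we replace $\omega$ by
$$\omega+(na-\omega(\tau_\alpha))\mathbf 1_{K\le1}.$$
The response is $\mathcal N^k_{n,m}=\varepsilon^{-n}\omega(\tau_\alpha)/n$. We have a solution of (1) as soon as $x=\mathcal N^k$ and (3) holds.

**Lemma 1.** *Let $|x|_\varepsilon\le C\varepsilon$ and let the slow data be admissible. For small $q$, and then small $k$, the auxiliary problem has a solution whose nonplanar part is at most $C_q\sqrt k$. The response is continuous under coordinatewise convergence of $x$ and local convergence of the slow data (uniform for $U_l$, in $L^1$ for $V_l$).*

*In the norm $|\cdot|_\varepsilon$, its Lipschitz constant with respect to $x$ and to $(U_l,V_l)/U_1^*$ is at most $C_q$. For its part with $n>n_2$ the constant is at most $C_q(n_2^{-1}+k)$. As $k\to0$ it converges uniformly to the response $\mathcal N^0$ of system (10)–(11) below.*

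*Proof. Norms.* Let $\langle n\rangle=1+|n|$, $\langle K\rangle=1+K$ and $\langle\alpha\rangle^2=1+n^2+K^2$. Put
$$\mathfrak a(\tau)=\frac{c}{|x|_\varepsilon}\sum|n|^7e^{|n|}|a_\alpha|\,\delta_k(\tau-\tau_\alpha)\mathbf 1_{K\le1},\qquad\rho(\tau)=\rho_0+\int_\tau^\infty e^{\tau-s}\mathfrak a(s)\,ds .$$
Here $0\le\rho_0\le1/8$, and $c$ is so small that $\rho\le1/4$. Define
$$w=\langle\alpha\rangle^6e^{|\eta+n|+\rho|\eta|},\qquad D=|n|+K^2+\mathfrak a|\eta|,$$
$$\|f\|_p=\sup_j\sum_\alpha\|w_\alpha f_\alpha\|_{L^p(j,j+1)},\qquad\|f\|=\|f\|_\infty+\|Df\|_1 .$$
Then $\|Kf\|_2\le C\|f\|$, and
$$w_{\beta+\gamma}\le Cw_\beta w_\gamma/\min(\langle\beta\rangle,\langle\gamma\rangle)^6. \tag{7}$$
Since $\partial_\tau|\eta+n|=-|n|$ for $|\eta|<|n|$, every nonzero mode that is not slow satisfies $(\log w)'-\mu K^2\le-D/2$. Hence $\|f\|\le C\|\mathcal Lf\|_1$. The damping also absorbs any fixed power of $1+\langle n\rangle(\tau-s)$ in a propagator from $s$ to $\tau$.

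For a nonplanar mode put
$$Y=\frac{|\psi|}K+\frac{(\langle n\rangle+h)|\zeta|}h,\qquad|\mathbf F|_\alpha=(\langle n\rangle+h)|F^u|+h(|F^V|+|F^W|).$$
We have $h\ge|ql|/2$ and $h\ge k|n|$. It follows that $|\mathbf U|_\alpha\le CY$, and that the force in (2) feeds $Y$ at a rate at most $C|\mathbf F|_\alpha$.

Integrate (2), using $\int|n|K^{-2}d\tau\le\pi/\min K$. The propagator of $Y$ exceeds the scalar one by at most
$$C(1+\tau-s)\frac{K(s)}{\min_{[s,\tau]}K}\le C\big(1+\langle n\rangle(\tau-s)\big)^2\frac{\min(1,K(s))}{\min(1,\min_{[s,\tau]}K)}. \tag{8}$$
The last quotient is at most $1/\min(1,h)$. It equals $1$ for trailing modes, those with $n\eta\le0$. Finally, $|V|\le Y/K$ gives, for oblique modes,
$$\|(1+h)V\|_2\le Cq^{-1/2}\|Y\|,\qquad\|\langle\alpha\rangle V\|_1\le C\log(1/q)\,\|Y\|. \tag{9}$$

Split $(\bar u,V)$ into the part $(\bar u^0,V^0)$ produced by $na\mathbf 1_{K\le1}$ and a remainder $(\bar u^1,V^1)$. Put
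$$[\bar u,V]=\|\langle n\rangle\bar u\|+\|(1+h)\langle\alpha\rangle V\|_1 .$$
The condition $K\le1$ holds for a time at most $2/|n|$, so $[\bar u^0,V^0]\le C\varepsilon$.

For the moment treat three quantities as given inputs of size at most $k^{1/4}$:

- the remainder, in the norm $[\bar u^1,V^1]+\|V^1\|_2$;
- the source $f^b$, in the norm $\|(1+h)f^b\|_1$;
- the force of nonplanar pairs on the oblique modes, in the norm $k^{-1/2}\||\mathbf F|_\alpha\|_1$.

The equations for $b$, for the oblique modes and for $\omega$ are then linear, and we solve them in this order. We give $b$ the extra weight $1+h$, and $\omega$ the extra weight $\langle n\rangle/\langle K\rangle$.

*Advection by a planar mode $\beta$.* Here
$$|\mathbf U_\beta\cdot\kappa_\gamma|\le|n_\gamma\bar u_\beta|+|\eta_\gamma V_\beta|+|qlW_\beta| .$$
If $\langle\beta\rangle\le\langle\gamma\rangle$, then (7) absorbs the ratio of the extra weights. The first and third terms are estimated in $L^\infty\times L^1$, the term with $V^1$ in $L^2\times L^2$, and the term with $V^0$ by the part $\mathfrak a|\eta|$ of $D$. If $\langle\beta\rangle>\langle\gamma\rangle$, the ratio is at most $C\langle n_\beta\rangle\langle\gamma\rangle$, and we use $L^1\times L^\infty$.

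So the advection operators in (4), followed by $\mathcal L^{-1}$, have norm $C\varepsilon+o(1)$, and $\|(1+h)W\|\le C\chi\varepsilon+o(1)$. On oblique modes the norm is $C(\varepsilon/q+\chi\varepsilon)+o(1)$, because $|ql|/\min(1,h)\le C\langle\gamma\rangle$.

*The term $(\mathbf U_\gamma\cdot\kappa_\beta)\mathbf U_\beta$, with $\beta$ planar and $\gamma$ nonplanar.* Including the loss in (8), its size is at most
$$C\Big(\frac{|n_\beta|Y_\gamma}{\langle n_\gamma\rangle+h_\gamma}+|\eta_\beta V_\gamma|\Big)\Big(\frac{\langle n_\alpha\rangle+h_\alpha}q|u_\beta|+(1+h_\alpha)(|V_\beta|+|W_\beta|)\Big).$$
For the products containing $Y_\gamma$, put $\beta$ in $L^1$ and $\gamma$ in $L^\infty$. For those containing $V_\gamma$, use $\eta_\beta V_\beta=-n_\beta\bar u_\beta$ and $L^2\times L^2$ with (9). The one exception is the product $V_\gamma u_\beta$ with $\langle\gamma\rangle\ge\langle\beta\rangle$, where the second bound in (9) applies. The total operator norm on oblique modes is
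$$C(\varepsilon q^{-3/2}+\chi\varepsilon q^{-1/2})+o(1)\le Cq^{1/4}+o(1).$$
The Neumann series therefore converges. Its source comes from the slow modes, so $\|Y\|\le C_q\sqrt k$.

*Two nonplanar modes.* Here $|\mathbf U_\beta\cdot\kappa_\gamma|\le C_qY_\beta\langle\gamma\rangle$, and the ratio of the extra weights is at most $C_q\langle\beta\rangle$. Only one derivative falls on the higher mode. Hence
$$\big\|(\langle n\rangle+h)|F^u|+(1+h)(|F^V|+|F^W|)\big\|_1\le C_qk,$$
and therefore $\|\langle n\rangle\omega/\langle K\rangle\|\le C_q$. At $\tau=\tau_\alpha$ this gives the gain $n^{-1}+k$ in the response.

*Closing the estimates.* On $K>1$ the new remainder is at most $C_qk$, by (5). On $K\le1$ write the advection coefficient as $n_\alpha\bar u_\beta+\eta_\alpha V_\beta$ and integrate (4) from $\tau_\alpha$. Every term then carries a factor $K$ or $|n(\tau-\tau_\alpha)|\le K$. So $|\omega(\tau)-\omega(\tau_\alpha)|\le K\omega^\sharp_\alpha$, with constants $\omega^\sharp_\alpha$ satisfying $\|\langle n\rangle\omega^\sharp\mathbf 1_{K\le1}\|_\infty\le C_q$. Thus
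$$|\bar u^1|\le Ck\omega^\sharp,\qquad|V^1|\le Ck|n|\omega^\sharp/K .$$
On $K\le1$ we have $\|k/K\|_{L^2}\le C\sqrt k$ and $\|kn/K\|_{L^1}\le Ck\log(1/k)$.

All three inputs are thus returned with size $C_q\sqrt k$. The map is analytic on the complex ball of radius $k^{1/4}$, so by Cauchy's estimate it contracts the ball of half that radius. This proves existence.

The same product estimates give the Lipschitz bounds. When two sets of amplitudes are compared, one adds to $\mathfrak a$ the profile of their difference, normalized in each unit interval.

*Locality and the limit.* These estimates also hold with $\langle\alpha\rangle^5$ in place of $\langle\alpha\rangle^6$, and with a factor $e^{-|j|/10}$ in the norms of differences. In these weaker norms, distant times and large $n$ contribute uniformly little. So each output depends, up to a uniformly small error, on finitely many amplitudes and on the slow data in a bounded interval. This proves continuity.

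As $k\to0$ the three inputs vanish, and the Neumann series converge uniformly. For finitely many amplitudes, each of their terms is a finite sum of time-ordered integrals. In these integrals $\bar u^0$ and $\eta V^0$ are bounded and tend to zero in $L^1$, while $\delta_k\to\delta$. During a burst we use $\int\delta_k\,d\tau$ as the time variable, and only the terms containing $V^0$ survive. Each integral therefore converges, uniformly over the data. Invariance under integer time shifts and the gain $n^{-1}+k$ give convergence in $|\cdot|_\varepsilon$. ∎

We write the limit in physical variables, with $X$ conjugate to $n$. Let $A=i\sum a_{n,m}e^{inX}\delta(\tau-m/n)$, and let $\bar W$ be the planar field $b$. From now on $u,V$ denote the nonplanar fields. Put $\Delta=\partial_y^2+\partial_z^2$, $\phi=\Delta V$ and
$$\mathcal D=\partial_\tau+y\partial_X+A\partial_y+\bar W\partial_z-\mu\Delta .$$
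At a burst, the terms containing $A$ act alone for a unit of auxiliary time. Apart from the slow components, (2) and (4) become
$$\mathcal D\bar W=\chi A,\qquad\mathcal Du=-V,\qquad\mathcal D\phi=A_X(u_{yy}-u_{zz})+2(\bar W_Xu_z)_y+\bar W_{yy}V_z. \tag{10}$$

The planar vorticity $\Omega$ has coefficients $-k\omega/\pi$ and satisfies $\mathcal D\Omega=\partial_y(\partial_X\langle u^2\rangle_z+\partial_y\langle uV\rangle_z)$. Put $\tilde\Omega=\Omega+\frac12\partial_y^2\langle u^2\rangle_z$. For planar $f$ we have $\mathcal D\partial_y^2f=\partial_y^2\mathcal Df-2f_{Xy}$. Therefore
$$\mathcal D\tilde\Omega=-\partial_y^2\big\langle\mu u_y^2+\mu u_z^2-\varrho u\big\rangle_z,\qquad\varepsilon^n\mathcal N^0_{n,m}=-\frac{\pi}{kn}\tilde\Omega_{n,m}(m/n). \tag{11}$$
Here $\varrho(\tau,z)$ is the residual of the streak equation in (3). Since $u\propto\sqrt k$, the response does not depend on $k$.

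Consider one pair $\pm l$, with streak $U(\tau,z)$. The streak shifts the fluid in the streamwise direction, and we remove this effect by setting $\hat u=u-U$, $\hat V=V+\bar WU_z$ and $\hat\phi=\Delta\hat V$. Substitution shows that the oblique components of $(\hat u,\hat\phi)$ satisfy the last two equations of (10), with the additional source
$$\xi^2(A_XU-\chi AU_z)+(\bar W_{yy}-\xi^2\bar W)(U_\tau+\mu\xi^2U)_z+\xi^4\bar W^2U \tag{12}$$
in the equation for $\hat\phi$. The roll contributes a source of the same size as the middle term.

**Lemma 2.** *Suppose that the part of $x$ with $n\ge2$ is $O(\varepsilon^2)$ in $|\cdot|_\varepsilon$. For small $k$, in $L^1$ of each unit interval,*
$$F_l^u=O(q^2\xi^2)U_l^*,\qquad F_l^V=-\mu^2q^2\xi^2U_l\sum_jx_{1,j}^2\varkappa(\tau-j)+O(q^{1/2}\xi^4)U_l^*, \tag{13}$$
*where $\varkappa(s)=c_\mu^{-1}e^{-2\mu s^3/3}\mathbf 1_{s>0}$.*

*Proof.* By the convergence just proved it suffices to take $k=0$. Then $\bar W=O(q)$. The first term of (12) creates trailing modes, for which (8) has no loss. Any other source in $\hat\phi$ costs at most a factor $C/\xi$ in $Y$. So $\|\hat Y\|\le C(\xi\varepsilon+\xi^2q)U_l^*$.

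Averaging (10) over $X$ and $y$ gives
$$F^u=-\langle\bar W\hat u_z\rangle,\qquad F^V=\langle\bar W^2\rangle U_{zz}-\langle A_X\hat u\rangle-\langle\bar W\hat V_z\rangle .$$
The error terms follow from (9), $\xi\ge q$ and $\varepsilon=q^{7/4}$. The mode $(1,j)$ of $\bar W$ is $\chi\varepsilon x_{1,j}e^{-\mu(\tau-j)^3/3}\mathbf 1_{\tau>j}$, and apart from these modes and their conjugates the field is $O(\chi\varepsilon^2)$. The choice of $\chi$ now gives (13). ∎

*Echoes*.— We next let $q\to0$, keeping only the slow modes $l=\pm1$. The limit is a sum of diagrams.

A diagram for the output $(n,m)$ at time $\tau=m/n$ contains one conjugate burst $(-1,-j_0)$. It also contains $r\ge1$ ordered inputs $(n_i,m_i)$, with $n_i\ge1$ and times $\tau_i\in(j_0,\tau)$. They satisfy $\sum n_i=n+1$ and $\sum m_i=m+j_0$.

The conjugate burst starts a line $a$, and input 1 starts a line $b$. The lines merge at a time $s_*\in(\tau_1,\tau)$. Every other input is attached to a line present at its time. Each line has a wave number $\eta(s)$, which starts at $0$ and has as its slope minus the total harmonic collected so far. At the merger the wave numbers add. Their total is
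$$H(s)=s-j_0-\sum_in_i(s-\tau_i)_+ ,$$
which is concave and positive on $(j_0,\tau)$. Moreover $\eta_b\le0$, and $\eta_a=H+|\eta_b|$ is concave.

Let $\eta_i$ be the wave number, at time $\tau_i$, of the line to which input $i$ is attached. For $\tau\in(j,j+1]$ put $G=G_0\,\mathcal U(j)^2$ and
$$\mathcal N_{n,m}=-\frac Gn\sum\frac{x_{1,j_0}\prod_ix_{n_i,m_i}}{(r-1)!}\int H(s_*)^2(s_*-j_0)\,n_1(s_*-\tau_1)\prod_{i\ge2}\eta_i\;e^{-\mu\int\sum\eta^2ds}\,ds_*. \tag{14}$$
The outer sum is over diagrams, and the sum in the exponent is over the lines present.

**Lemma 3.** *There is $c_0>0$ with the following property. Fix $\varepsilon_0>0$ and let $|x|_{\varepsilon_0}\le c_0$. For small $q$, the map $x\mapsto(n\mathcal N^0_{n,m})$ is Lipschitz in $|\cdot|_{\varepsilon_0}$, uniformly in $q$. Moreover $|\mathcal N^0-\mathcal N|_{\varepsilon_0}\to0$ uniformly as $q\to0$.*

*Proof.* Multiply each mode by $(\varepsilon_0/\varepsilon)^n$, which preserves the equations. The bursts become $\varepsilon_0^nx_{n,m}$ and $-\lambda^n\varepsilon_0^nx_{n,m}$, with $\lambda=(\varepsilon/\varepsilon_0)^2$. Regard $\lambda$ as a complex variable with $|\lambda|\le q$.

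We remove the loss in (8) by the multiplier
$$M=\frac{\min\big(1,\sqrt{\eta_+^2+q^2}\big)}{q}\ \ (n>0),\qquad M=\frac1q\ \ (n=0),\qquad M=q^{n-1}\min\big(1,\sqrt{\eta_-^2+q^2}\big)\ \ (n<0).$$
The last quotient in (8) is exactly $M(s)/M(\tau)$.

Let $\beta$ be a mode of $A$, $\bar W$ or $\bar W^2$ of degree $d$ in $\lambda$. There are three possibilities:

- $d=0$, $n_\beta>0$ and $\eta_\beta\le0$;
- $d\ge1$, $n_\beta=-d$ and $\eta_\beta\ge0$;
- $d\ge1$ and $n_\beta\ge1-d$.

In each case the definition of $M$ gives $M_\beta\le q^{-d}$ and $M_{\beta+\gamma}\le q^{-d}M_\gamma$. The factor $\lambda^d$ compensates for this.

Take $\rho_0=\frac18,\frac1{16},0$ for $\bar W$, $\hat Y$, $\tilde\Omega$ respectively, so that powers of $\eta$ cost nothing in passing from one field to the next. Repeat the product estimates of Lemma 1 for $M\hat Y$. The terms with $A$ have norm $Cc_0$. Those with $\bar W$ have norm at most $C\chi q\log(1/q)$, which tends to zero. In units of $qU_1^*$, the source $q^2A_XU$ is bounded, and the other sources are $O(\chi q)$.

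Thus $\|M\hat Y\|\le CqU_1^*$. By (11), $\|\langle n\rangle\tilde\Omega\|\le C(qU_1^*)^2$, analytically in $|\lambda|\le q$.

At $\lambda=0$ all modes are trailing, so $\tilde\Omega_{n,m}(m/n)=0$. The terms of degree at least two are $O(\lambda^2/q^2)$. At the actual value of $\lambda$ this is $O(q^{3/2}\lambda)$.

Let $\hat Y_1$ be the size of the coefficient of $\lambda$ in the oblique field. Cauchy's estimate gives $\|M\hat Y_1\|\le CU_1^*$. Only its modes with $\eta>0$ can reach the output, since all other factors have $\eta\le0$. On those modes $M\ge\min(1,K)/q$, so $\min(1,K)\hat Y_1$ is bounded by $CqU_1^*$.

This bounds the contribution of $u_y^2$ to (11) uniformly in $q$. It also shows that the contributions of $u_z^2$, $\varrho u$ and $\bar W$ tend to zero. The factor $1/n$ in (11), the definition of $U_1^*$ and Cauchy's estimate in $x$ give the Lipschitz statement.

By locality it remains to take the limit for finitely many bursts. A burst creates $\hat\phi=-q^2|n|\varepsilon^{|n|}xU$ at $\eta=0$. Since $\int_0^\infty(n^2s^2+q^2)^{-1}ds=\pi/(2q|n|)$, it leaves behind
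$$\hat u=-\tfrac\pi2q\,\varepsilon^{|n|}xU,\qquad\hat\phi=o(q)\,\varepsilon^{|n|}U .$$

Afterwards, with the viscous factor removed, $\hat u'=\hat\phi/\eta^2$ and $\hat\phi'=0$. So $P=n\hat u-\hat\phi/\eta$ is constant, and $(\eta\hat u)'=-P$. By (10), a later burst multiplies both $P$ and $\eta\hat u$ by $\eta a$. On a line born at time $\tau_1$ with harmonic $n_1$, therefore, $\eta\hat u$ equals $-n_1(s-\tau_1)$ times the initial amplitude and these factors. Inserting the two lines into $\mu u_y^2$ in (11) gives (14), by dominated convergence. ∎

*Free signs*.— In this section $O(\cdot)$ and $o(\cdot)$ refer to $\mu\to\infty$, and constants are absolute. Define $N$, $G_0$ and $\Lambda$ by
$$8N\cos\frac\pi8=\Big(1-\frac{\pi^2}{18}\Big)\mu+\sqrt\mu,\qquad G_0=12N^8,\qquad\Lambda=0.845N .$$
Then $N/\mu\to0.06111\ldots$ and $8\Lambda/\mu\to0.41312\ldots$

By shift invariance we consider outputs with $0<\tau\le1$. We call $x_j=x_{1,j}$ the *main* bursts. The outputs $(n,1)$ form the *chain*, which ends in the next main burst $x_1$.

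Two families of diagrams feed the chain directly. For $j_0=0$ the only input is $(n+1,1)$, and the diagram equals $-Gx_0e_nx_{n+1,1}$, where
$$e_n=\frac{\iota_n}{12n^7}e^{-\frac{\mu}{3n(n+1)^2}},\qquad\iota_n=\frac{12n^3}{(n+1)^4}\int_0^1v(1-v)^2(n+v)\exp\Big(-\mu\frac{nv^2+2v^3/3}{n^3(n+1)^2}\Big)dv\le1 .$$

For $j_0=-1$ all inputs lie at time $0$, because $H(0)$ is a positive integer. If input 1 has harmonic $i$, the integral in (14), divided by $n$, is
$$c_{n,i}=\frac i{n^3}e^{-\frac\mu3-\frac\mu{3n}}\int_0^1v(1-v)^2\Big(1+\frac vn\Big)\exp\Big(-\frac{\mu iv^2}{n^2}+\frac{2\mu i(n-i)v^3}{3n^3}\Big)dv .$$

For $1\le i\le r+1$ put
$$\Phi_{i,r}(g)=\sum_{n\ge\max(1,r)}\frac{(-g)^n\,c_{n,i}\,e_1\cdots e_{n-1}}{(n-r)!},\qquad\Phi=\Phi_{1,0}.$$
If only main bursts started the chain, we would have $x_1=x_{-1}\Phi(Gx_0^2)$. Near a steep zero of $\Phi$, a small change of $|x_0|$ then selects either sign of $x_1$. The next two lemmas justify this.

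**Lemma 4.** *For large $\mu$ there is an interval $I\subset[G_0,(1+400/\mu)G_0]$ on which $|\Phi|\le4$, with the values $4$ and $-4$ at its two ends. Put $n_0=\lfloor\mu/1000\rfloor$. On $I$, $|\Phi_{i,r}|\le(C\mu)^re^{2\sqrt\mu}$ for $r\le n_0$, and $|\Phi_{i,r}|\le(C\mu)^re^{C\mu}$ for all $r$.*

*Proof.* Write $g=12\tilde N^8$ with $N\le\tilde N\le N+3$. The $n$th term of $\Phi$ is $(-1)^nB(n)\tilde N^{8n}/n!^8$, where
$$B(n)=12n^7c_{n,1}\prod_{p<n}12p^7e_p .$$
The terms with $n\le n_0$ total at most $e^{0.05\mu-\mu/3}$.

We have $\iota_p\ge c\min(1,p^4/\mu)$. For complex $p$ with $\operatorname{Re}p\ge C\mu^{1/4}$, we have $\log\iota_p=-\frac{18}{5p}+O(|p|^{-2}+\mu|p|^{-4})$. Continue the product over $n_0\le p<n$ to complex $n$ as $\exp\sum_{j\ge0}[f(n_0+j)-f(n+j)]$, with $f(p)=\log(12p^7e_p)$. Since $\sum_{p\ge1}p^{-1}(p+1)^{-2}=2-\pi^2/6$, we obtain on $\operatorname{Re}n\ge n_0$
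$$B(n)=B_0\Big(\frac nN\Big)^{2/5}e^{-\mu/3n}\big(1+O(1/\mu)\big),\qquad\log B_0=-\Big(1-\frac{\pi^2}{18}\Big)\mu+O(\mu^{1/4}\log\mu).$$

Write the sum over $n>n_0$ as a contour integral against $\pi/\sin\pi n$. The contour consists of the half-lines $\operatorname{Im}n=\pm\tilde N\sin\frac\pi8$, $\operatorname{Re}n\ge n_0+\frac12$, and the vertical segment joining them.

By Stirling's formula, the exponent in the upper half is $8n(1-\log(n/n_s))$, with $n_s=\tilde Ne^{i\pi/8}$. Along the half-line its real part has derivative $-8\log(|n|/\tilde N)$. So it has a unique, nondegenerate maximum at the saddle $n_s$.

Along the upper half of the segment the derivative is $8(\arg n-\pi/8)$. The maximum there is at an end, and both ends lie lower than the saddle by a multiple of $\mu$. Laplace's method gives, uniformly in $\tilde N$,
$$\Phi(g)=B_1e^{8(\tilde N-N)\cos\frac\pi8}\Big[\cos\big(8\tilde N\sin\tfrac\pi8+\vartheta\big)+o(1)\Big],\qquad\log B_1\sim\sqrt\mu,$$
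with $B_1$ and $\vartheta$ independent of $\tilde N$. The phase varies by more than $2\pi$, which yields $I$.

In $\Phi_{i,r}$ the integrand is multiplied by $n(n-1)\cdots(n-r+1)\,c_{n,i}/c_{n,1}$. For $r\le n_0$ this is at most $Ci(2|n|)^r$ on the contour, and the same estimates apply. The last bound follows from $\sum_n\tilde N^{8n}/(n!^7(n-r)!)\le\tilde N^re^{8\tilde N}$. ∎

To control all other diagrams, define $\Psi$ on $[0,1]$ by
$$\Psi''=\mu\tau-7\tau^{-2}\mathbf 1_{\tau>1/\Lambda},\qquad\Psi(0)=\log\Lambda,\qquad\Psi(1)=\tfrac98\log\mu .$$
Put $Z_{n,m}=|x_{n,m}|e^{n\Psi(m/n)}$, $\theta(\tau)=\tau^3/12-0.085$ and $m_0=\lceil\mu^{3/4}\rceil$. Let $\mathcal B$ be the set of amplitudes with $n\ge2$ that satisfy, in each period shifted to $(0,1]$,
$$|x_{2,1}|\le\frac7{G_0e_1},\qquad\sum_{n\ge3}Z_{n,1}\le e^{-0.046\mu},\qquad\sum_{m\ge2}Z_{n,m}\,e^{-\mu\theta(m/n)}\mu^{-\min(m,m_0)}\le1. \tag{15}$$
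Since $e_1\asymp e^{-\mu/12}/\mu$, we have $Z_{2,1}\le\mu^Ce^{-\mu/24}$. Since $\theta\le-1/600$, the sum of all $Z_{n,m}$ with $n\ge2$ in a period is at most $e^{-0.001\mu}$.

**Lemma 5.** *Let $|\mathcal U(j)-1|\le500/\mu$ and $g_j=G_0\,\mathcal U(j)^2x_j^2\in I$ for all $j$, and let the other amplitudes lie in $\mathcal B$. Let $p$ be a perturbation with $\sum e^{n\Psi}|p_{n,m}|\le e^{-\mu}$ in each period.*

*For $m\ge2$ put $\tilde x=\mathcal N(x)+p$. For $m=1$ write $(\mathcal N+p)_{n,1}=-Gx_0e_nx_{n+1,1}+f_n$, and solve the chain exactly:*
$$\tilde x_{n,1}=Q_n^{-1}\sum_{n'\ge n}Q_{n'}f_{n'},\qquad Q_n=\prod_{i<n}(-Gx_0e_i).$$
*Then the part of $\tilde x$ with $n\ge2$ lies in $\mathcal B$, and $|\tilde x_{1,1}-x_{1,-1}\Phi(g_0)|\le1$.*

*Proof.* Note that $|x_j|$ and $G/G_0$ are $1+O(1/\mu)$. Also $\sum\eta^2\ge H^2$, and
$$H''=\delta_{j_0}-\sum n_i\delta_{\tau_i}+n\delta_\tau$$
when $H$ is extended by zero.

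*Diagrams with $j_0=0$.* Integration by parts gives
$$n\Psi(\tau)-\sum n_i\Psi(\tau_i)-\mu\int H^2=-\log\Lambda-7\int_{s>1/\Lambda}\frac H{s^2}+\mu\Gamma,\qquad\Gamma=\int_0^\tau H(s-H). \tag{16}$$

First let $r=1$ and $m\ge2$. Then $\Gamma=\tau\tau_1(\tau-\tau_1)/6\le(\tau^3-\tau_1^3)/18$. Without its exponential, the coefficient in (14) is at most $G\tau^4\tau_1^3/(12m^2)$. The integral of $H/s^2$ is at least $\log_+(\Lambda\tau_1)$. So the gain in the last norm of (15) is at most
$$(1+o(1))\,\frac{(1+1/n)^4}{4\cdot0.845^8}\,e^{-\mu(\tau^3-\tau_1^3)/36}\le0.97 .$$
For $n\ge1000$ this follows from $4\cdot0.845^8>1.039$. For smaller $n$ the exponential tends to zero.

We show that all remaining contributions to that norm are $o(1)$. For $r\ge2$, a weighted diagram is at most
$$C\mu^8\,\frac{2^r}{(r-1)!}\,e^{\mu(\Gamma-\theta(\tau))}\prod Z_i .$$

Suppose all inputs have $m_i=1$. Since $H(s-H)\le s^2/4$, we have $\Gamma-\theta(\tau)\le0.085-\tau_{\min}^3/12$. Up to $o(1)$, the total exponent divided by $\mu$ is at most

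- $0.085-\frac1{96}-\frac1{12}$ for two inputs $(2,1)$;
- $0.085-\frac1{24}-0.046$ for any other pair;
- $0.085-\frac r{24}$ for $r\ge3$.

All three are negative.

Suppose instead that some input has $m_i\ge2$. Put $J_i=n_i(s-\tau_i)_+$. Then $\Gamma\le\sum\Gamma_i$, where $\Gamma_i=\int_0^\tau J_i(s-J_i)\le\theta(\tau)-\theta(\tau_i)$. That input therefore cancels $e^{-\mu\theta(\tau)}$, up to $e^{o(\mu)}$. After summation, each further input contributes a factor $Z_ie^{\mu\Gamma_i}$ of at most

- $e^{-0.001\mu}$ if $m_i\ge2$;
- $e^{(1/216-0.046)\mu}$ if it is $(n_i,1)$ with $n_i\ge3$;
- $\mu^C\exp\big(-\mu\int_\tau^1(1-s)(2s-1)\,ds\big)$ if it is $(2,1)$.

Two inputs $(2,1)$ force $\tau\le2/3$. The sum is thus exponentially small, with one exception: $r=2$, the inputs are $(2,1)$ and $(n',m')$, and $\tau>0.99$.

In the exceptional case the output is $(n'+1,m'+1)$. Put $\tau'=m'/n'=1-d$. Then $\int H^2\ge\frac1{12}-\frac{d^3}3$. Since $n\tau=n'\tau'+1$ and $\Psi''\ge0.9\mu$ on $[\tau',1]$,
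$$n\Psi(\tau)-n'\Psi(\tau')\le\Psi(1)-0.4\mu d^2 .$$
In units of $|x_{n',m'}|e^{\mu d^3/3}$, the diagrams have the following sizes.

- If input 1 is $(2,1)$ and $s_*<\tau'$, the integrand is that of $e_1$. By (15) the size is $O(d/n)$.
- If input 1 is $(2,1)$ and $s_*>\tau'$, the extra damping $2\mu\int\eta_a|\eta_b|$ gives $O(e^{-c\mu}/n)$.
- If input 1 is $(n',m')$, then $s_*$ ranges over an interval of length $d/n$, and the size is $O(\mu d^4/n^2)$.

The gain in $Z$ is therefore at most $C\mu^{9/8-1/2}/n$. For $m'\ge m_0$ this is $O(\mu^{-1/8})$. For $m'<m_0$ the weight in (15) supplies another factor $1/\mu$.

*Diagrams with $j_0\le-1$.* On past periods replace $\Psi$ by the smaller function $\Psi(s)-s(\Psi(1)-\Psi(0))$, extended periodically. The resulting continuous function has second derivative at most
$$\mu\{s\}-\big(\mu/2-7\Lambda-O(\log\mu)\big)\sum_{j\le0}\delta_j,$$
where $\{s\}$ is the fractional part. Main bursts now have weight $\Lambda$.

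Let $\bar\eta$ equal $\eta_a$ before $s_*$ and $H$ afterwards. The analogue of (16) bounds the exponent by
$$\mu\int\big(H\{s\}-\bar\eta^2\big)\,ds-\big(\mu/2-7\Lambda-o(\mu)\big)\sum_{j_0<j\le0}H(j).$$
Each $H(j)$ is a positive integer. In particular, no input lies in $(j_0,j_0+1)$, and the integral over that period vanishes. Main bursts at time $j_0+1$ have $\eta_i=1$, so they sum to $e^{\Lambda+O(1)}$. The first period thus contributes $e^{-\mu/2+8\Lambda+o(\mu)}\le e^{-0.0868\mu}$.

On a later full period $(j-1,j]$, concavity gives $\bar\eta\ge\max(1,H,\bar\eta(j)/2)$. The integral over it is then at most $-\bar\eta(j)/4$. Main bursts at time $j$ sum to at most $e^{2(1+o(1))\Lambda\bar\eta(j)}$. The other inputs sum to at most $e^{o(1)(\bar\eta(j-1)+1)}$. Summing over the positive integers $\bar\eta(j)$ leaves at most $e^{-0.28\mu}$ for each such period.

On $(0,\tau)$ the integral is at most $\tau^3/12$. The remaining factors are polynomial in $\mu$ and $|j_0|$. So, in the norm $\sum Z_{n,m}e^{-\mu\tau^3/12}$,
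$$\text{the diagrams with }j_0=-1\text{ total at most }e^{-0.0865\mu},\qquad\text{those with }j_0\le-2\text{ at most }e^{-0.36\mu}. \tag{17}$$
Since $0.0865>0.085$, the last condition of (15) holds for $\tilde x$.

*The chain.* For $m=1$ and $j_0=-1$, the integral over $(0,\tau)$ is negative. So (17) gives
$$\sum_n e^{n\Psi(1/n)}|f_n|\le e^{-0.086\mu}.$$

Put $R_n=|Q_n|e^{-n\Psi(1/n)}$ and $n_*=(N^8/\Lambda)^{1/7}$. For $n\le2n_*$, integration of $\Psi''$ and Stirling's formula give
$$R_n=\exp\Big(\mu\sum_{i<n}\frac1{6i^2(i+1)^2}+o(\mu)\Big)\times\begin{cases}(N/\Lambda)^{8n},&n\le\Lambda,\\ e^{-7\Lambda}\,n_*^{7n}/n!^7,&n\ge\Lambda.\end{cases}$$
Beyond $2n_*$ we have $R_{n+1}\le R_n/2$. Up to factors $e^{o(\mu)}$, the sequence increases until $n_*$ and then decreases. Its maximum is below $e^{0.13\mu}$, since the sum is less than $0.049$ and $7(n_*-\Lambda)<0.077\mu$.

It follows that $p$ and the diagrams with $j_0\le-2$ contribute $o(1)$ to $\tilde x_{1,1}$. Define $d_i$ by $\sum d_iv^i=\exp\sum_{n\ge2}x_{n,0}v^n$. The diagrams with $j_0=-1$ contribute exactly
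$$x_{1,-1}\sum_{r\ge0}\sum_{i=1}^{r+1}x_{i,0}\,d_{r+1-i}\,x_0^{-r-1}\,\Phi_{i,r}(g_0).$$
The term $r=0$ is $x_{1,-1}\Phi(g_0)$. By (15),
$$\sum_{r\ge1}\sum_i\mu^{9r/8}|x_{i,0}d_{r+1-i}|\le Ce^{-0.001\mu}.$$
Lemma 4 shows that the terms with $r\ge1$ total $o(1)$; for $r>n_0$ the factor $\mu^{-r/8}$ beats $e^{C\mu}$. This proves the estimate for $\tilde x_{1,1}$. The first equation of the chain then gives the bound on $\tilde x_{2,1}$.

For $3\le n\le n_*$ use $Q_n\tilde x_{n,1}=\tilde x_{1,1}-\sum_{n'<n}Q_{n'}f_{n'}$. For $n>n_*$ use the defining sum. The monotonicity of $R_n$ gives
$$\sum_{n\ge3}\tilde Z_{n,1}\le e^{o(\mu)}\big(e^{-(1/24+1/216)\mu}+e^{-0.086\mu}\big)\le e^{-0.046\mu}.\qquad∎$$

*Stationarity*.— We now prove parts (a) and (b). Fix a large $\mu$ and a sign sequence $\varsigma$. The unknowns are admissible slow data, numbers $g_j\in I$, and $x=x'+x''+x'''$, where:

- $x'$ has main bursts $\varsigma_j\sqrt{g_j/G_0}\,/\,\mathcal U(j)$, and its other amplitudes lie in $\mathcal B$;
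- $x''$ is supported on $n>n_1$, with $|x''|_{\varepsilon_0}\le\delta_1$;
- $x'''$ is supported on $n>n_2$, with $|x'''|_\varepsilon\le\delta_2\le\varepsilon^2$.

The independent unknowns range over a convex set that is compact in the topology of Lemma 1. By (15) we can choose $\varepsilon_0$ so that $|x'|_{\varepsilon_0}\le c_0/2$. Put
$$E_1=\mathcal N^0(x'+x'')-\mathcal N(x'),\qquad E_2=\mathcal N^k(x)-\mathcal N^0(x'+x''),$$
where $\mathcal N^0$ uses only the slow modes $l=\pm1$. We define a map on the unknowns in three steps.

First, the new $x''$ is the part of $E_1$ with $n>n_1$, and the new $x'''$ is the part of $E_2$ with $n>n_2$. Let $p$ be the sum of the two remaining parts.

By Lemma 3, $|E_1|_{\varepsilon_0}\le C\delta_1+o(1)$ as $q\to0$, and its tail is at most $C\delta_1/n_1+o(1)$. Lemma 1 gives the same bounds for $E_2$ in $|\cdot|_\varepsilon$ as $k\to0$, with $C_q,\delta_2,n_2$ in place of $C,\delta_1,n_1$. Choose, in this order,
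$$n_1,\quad\delta_1,\quad q,\quad n_2,\quad\delta_2,\quad k .$$
Both balls are then preserved, and $p$ satisfies the hypothesis of Lemma 5.

Second, the new element of $\mathcal B$ is the $\tilde x$ of Lemma 5. The new $g_j$ is the point of $I$ nearest to
$$g_j\mp\varsigma_{j-1}\big(\tilde x_{1,j+1}-x'_{1,j+1}\big),$$
with the upper sign if $\Phi=4$ at the right end of $I$. At either end, Lemma 5 shows that $\varsigma_{j-1}(\tilde x_{1,j+1}-x'_{1,j+1})$ has the sign of $\Phi$. The correction therefore points inward. So a fixed point has $\tilde x_{1,j+1}=x'_{1,j+1}$.

Third, we update the slow modes. For $l\ge2$ we solve (3) with the computed forces. By (13), the new $|V_l|$ is at most
$$\Big(1+\frac1{\mu\xi^2}\Big)\big(1.1\mu^2q^2\xi^2+Cq^{1/2}\xi^4\big)U_l^*\le\tfrac13\mu\xi^2U_l^*,$$
and the new $|U_l|$ is at most $U_l^*/2$.

For $l=1$ use the time $s=\mu q^2\tau$, and write (3) as
$$\frac d{ds}\begin{pmatrix}\mathcal U-1\\\mathcal V-1\end{pmatrix}=\begin{pmatrix}-1&1\\-1&-1\end{pmatrix}\begin{pmatrix}\mathcal U-1\\\mathcal V-1\end{pmatrix}+\begin{pmatrix}0\\\mathcal U\sum_jx_{1,j}^2\varkappa(\tau-j)-2+\mathcal U\end{pmatrix}+O(q^{1/2}).$$
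Evaluate the last two terms on the old data, and take the bounded solution. The propagator has norm $e^{-s}$. Both it and $\mathcal U$ change by $O(q^2)$ per period, and $\int\varkappa=1$. Up to $o(1)$, the forcing may therefore be replaced by
$$\frac{g_j/G_0-1}{\mathcal U}+\frac{(\mathcal U-1)^2}{\mathcal U}.$$
Its modulus is at most $401/\mu$, so the first condition of (6) is preserved.

The derivative bound in (6) follows from the equations and (13). The compactness bounds follow from the estimates of Lemma 1, which use only the suprema of the slow data. Indeed $F_l^u=\xi\sum W_\beta u_\gamma$ is bounded, and $F_l^V$ is bounded in $L^1$ of each period.

The map is continuous, so it has a fixed point by the Schauder–Tychonoff theorem. There $x'=\mathcal N(x')+p$, and hence
$$x=\mathcal N(x')+E_1+E_2=\mathcal N^k(x).$$
Eq. (3) holds as well. We have a bounded classical solution of (1), which is smooth by parabolic regularity. By (5), the coefficient of $u_y$ at $\mathbf k=(k,0,\sigma)$ and $\tau=j$ is $i(k/\pi\tilde k)\,\varepsilon x_{1,j}$. This proves (a).

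For (b), let $\mathcal X$ be the closure of these solutions and their shifts by multiples of $T$, under locally uniform convergence. It is compact, and the burst signs map it continuously onto the full two-shift. Lift the fair Bernoulli measure to $\mathcal X$, and take a limit of its averages under the shift. This gives an invariant lift.

Next average over the torus that multiplies the mode $(n,m,l)$ by $e^{i(n\vartheta_1+m\vartheta_2+l\vartheta_3)}$. It consists of symmetries of (1), namely the horizontal translations and
$$\mathbf u\mapsto\mathbf u(x+Sy_0t,\,y+y_0,\,z,\,t).$$
The shift by $T$ preserves its Haar measure. Finally, average over time shifts in $[0,T)$.

The resulting measure is stationary and homogeneous, and has mean zero. Averaging the energy equation gives the balance of production and dissipation. The dissipation is positive because the fields are not constant.

The burst times can be read off from a realization. Let $v_j$ be the coefficient of $u_y$ at $\mathbf k$ at these times. The product $v_{j-1}v_{j+1}\bar v_j^{\,2}$ is invariant under the torus, and its sign is $\varsigma_{j-1}\varsigma_{j+1}$. These signs are independent and fair. The flow therefore has as a factor the suspension of the Bernoulli shift with roof $T$, whose entropy is $(\log2)/T$. This proves (b).

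*Statistical moments*.— It remains to prove (c). In the units used above, the streak gives $\langle u_x^2\rangle\ge ck$, and all nonplanar modes together contribute $O(k)$ to $\langle|\mathbf u|^2\rangle$.

By (5), the velocity of a burst is at most $C|a|k/(k+|\tau-\tau_\alpha|)$. Its mean square is therefore $O(k)$. The remaining planar velocities are $O(k)$ pointwise. Hence $\langle|\mathbf u|^2\rangle\asymp k$. At each main burst, however, (a) shows that the volume average of $u_y^2$ is bounded below independently of $k$.

The same bounds with an extra factor $kn$ give $\langle(\partial_xu_x)^2\rangle\le C_qk^3$. So
$$R_\lambda=\frac{\langle u_x^2\rangle}{\nu\langle(\partial_xu_x)^2\rangle^{1/2}}\ge ck^{-3/2}.$$
Since $k\asymp Re^{-1/5}$, the theorem follows. ∎

*Summary*.— Exact homogeneity, statistical stationarity and chaotic dynamics are compatible in a uniformly sheared fluid, with the mean shear as the only source of energy. This holds in every box at all large Reynolds numbers, and needs neither the forcing nor the boundary layers of [4]. Arbitrarily violent bursts occur in exact solutions, so remeshing is not necessary to produce them.

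The Reynolds numbers required by the proof are very large, and the solutions are of small scale. They are not shown to attract an open set of initial data. Their moments therefore need not be those seen in simulations, and the behaviour of the derivative skewness in fully developed turbulence remains open.
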